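\documentclass{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\std}{\mathrm{std}}\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bN}{\mathbf N}\newcommand{\bL}{\mathbf L}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
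\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\hgt}{ht}

\title{Periods of Eisenstein series as sums over fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group over a number field, and let $X$ be a smooth affine spherical variety of maximal rank, or a Whittaker induction of one. To a one-parameter group of automorphisms of $X$ we attach a parabolic subgroup $Q$, with Levi factor $L$, and a spherical $L$-variety $Y\subset X$. We prove that the regularized $X$-period of every cuspidal Eisenstein series is the $Y$-period of its constant term along $Q$. The period is therefore a sum over fixed points on $\check G/\check L$, as predicted by Ben-Zvi, Sakellaridis and Venkatesh. The proof is a rigidity argument, which is uniform in $X$ and needs no hypothesis on the cuspidal datum. We deduce the predicted sum of $L$-values for ten infinite families of dual pairs for general linear and symplectic groups.
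\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Fixed points and the global numerical conjecture}

Many automorphic periods are Euler products, but some are finite sums of Euler products. The relative Langlands duality of Ben-Zvi, Sakellaridis and Venkatesh predicts the terms of such a sum. Let $T^*X$ and $T^*\check X$ be dual hyperspherical varieties for $G$ and $\check G$.

\begin{conj}[{\cite[\S14.2]{BZSV}}, rough form]\label{conj}
Let $f$ be a Whittaker-normalized tempered automorphic form whose parameter has finitely many fixed points on $\check X$. Up to constants and ramified factors, the $X$-period of $f$ is the sum, over these points $x$, of the $L$-values of the graded representations $T_x\check X$.
\end{conj}

The basic varieties with several fixed points are the vector bundles $\check X=\check G\times^{\check L}\check V$, where $\check L$ is a proper Levi subgroup. For them the conjecture is a statement about Eisenstein series. For series induced from the Borel subgroup, sums of $L$-values already occur in \cite{Sa13}. For general inducing data, Lu and Xi \cite{LX}, after \cite{LWX}, treated $\check X=\GL_{p+q}/\GL_p\times\GL_q$. Li \cite{Li} treated the bundle $\std^\vee\boxtimes\wedge^2$ over $\GL_{2n+1}/\GL_1\times\GL_{2n}$. Both proofs unfold one particular period by a chain of Fourier expansions, and both impose a regularity condition on the cuspidal datum to remove the degenerate terms.

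This article gives a general reason for the sum over fixed points: it is the decomposition of the period into eigenfunctionals for the automorphisms of $X$.

\subsection{Periods with a symmetry}

We consider varieties $X=V\times^{HU}G$. Here $H$ is reductive, $V$ is a representation of $H$, and $U$ is the unipotent group, with its character, attached to an $\mathfrak{sl}_2$-triple commuting with $H$; see \S\ref{data}. If the triple is zero, $X=V\times^HG$ is smooth and affine. We say that $X$ has \emph{maximal rank} if a Borel subgroup has an open orbit with finite stabilizers.

A Schwartz function $\Phi$ on $X$ has a theta series $\Theta_\Phi$, and the period of $f$ is $\int_{[G]}f\Theta_\Phi$. For a cuspidal Eisenstein series $E=E(\varphi,\lambda)$ this integral usually diverges. It has a canonical invariant regularization $\cP_X^*(E,\Phi)$, meromorphic in $\lambda$ (Theorem \ref{reg}).

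A \emph{symmetry} of $X$ is an action of $\Gm$ that commutes with $G$ and respects these data. If $X$ has maximal rank, the generic stabilizer in $B\times\Gm$ is generated, up to finite index, by a rational cocharacter $\nu_0=(\mu_0,1)$. Let $Q=LN_Q$ be the parabolic subgroup defined by $\mu_0$. Let $Y$ be the component of the fixed locus of $\nu_0$ through the chosen generic point. It is an $L$-variety of the same kind as $X$. We have $L\neq G$ unless the symmetry comes from the centre of $G$.

\subsection{Main results}\label{results}

\begin{thm}[Theorem \ref{descent}, rough form]\label{A}
Let $X$ have maximal rank, and fix a symmetry. For every Levi subgroup $M$ and every cuspidal representation $\pi$ of $M(\A)$, the Eisenstein series induced from $\pi$ satisfy
$$\cP^*_X(E)=\cP_Y^*(E_Q)=\sum_{x\in(\check G/\check L)^{\check M}}\cP_Y^*(E_x).$$
Here $E_Q=\sum_xE_x$ is Langlands' formula for the constant term, and the period of $Y$ is twisted by an explicit modulus character.
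\end{thm}

In particular, the period vanishes unless $M$ is conjugate into $L$. If $\pi$ is generic and the period of $Y$ is a Rankin--Selberg integral, each term is an Euler product. We work this out for the following pairs, where $n\ge2$, $a=\lceil n/2\rceil$ and $b=\lfloor n/2\rfloor$.
\begin{center}
\begin{tabular}{c|ccc|cc}
 &$G$&$H$&$V$&$\check L$&$\check V$\\ \hline
A&$\GL_{n+1}$&$\SL_{a+1}\times\GL_b$&$\std$&$\GL_1\times\GL_n$&$\std^\vee\boxtimes\wedge^2$\\
B&$\GL_{n+1}$&$\GL_n$&$\wedge^2$&$\GL_{a+1}\times\GL_b$&$\std'$\\
C&$\GL_n$&$\GL_n$&$\wedge^2\oplus\std$&$\GL_a\times\GL_b$&$\std'$\\
D&$\GL_n$&$\Sp_{2b}$&$\std$ ($n$ even), $0$ ($n$ odd)&$\GL_a\times\GL_b$&$0$\\
E&$\Sp_{2n}$&$\Sp_{2a}\times\Sp_{2b}$&$\std$&$\GL_n\subset\mathrm{SO}_{2n+1}$&$0$
\end{tabular}
\end{center}
For a product of two groups, $\std$ refers to the second factor if $n$ is even and to the first if $n$ is odd. The representation $\std'$ is the same, dualized when $n$ is odd. Each row contains two families, one for each parity.

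\begin{thm}[Theorem \ref{euler}, rough form]\label{B}
Let $X=V\times^HG$ be in the table. For every cuspidal datum $(M,\pi)$ and every sufficiently large finite set $S$ of places, we have an identity of meromorphic functions of $\lambda$,
$$\cP_X^*(E(\varphi,\lambda),\Phi)=\sum_{x\in(\check G/\check L)^{\check M}}\mathcal C_{x,S}\;L^S\big(1,\pi_\lambda,T_x(\check G/\check L)\big)\,L^S\big(\tfrac12,\pi_\lambda,\check V_x\big),$$
where $\mathcal C_{x,S}$ is a local zeta integral of $\Phi$ and of the Whittaker function of $E$.
\end{thm}

This is the formula of Conjecture \ref{conj} for $\check X=\check G\times^{\check L}\check V$.

\begin{rmk}\leavevmode
\begin{itemize}
\item For regular cuspidal data, and with the period defined by continuous extension, row A with $n$ even is due to Li \cite{Li} and row D to Lu and Xi \cite{LX}. To our knowledge the other seven families are new.
\item Up to the centre of $H$, row B is the duality of row A read in the opposite direction. Row C is the opposite direction of the Bump--Friedberg integral. See \cite{TWZ} for the conjectural list of dual pairs for simple groups.
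\item The case $M=G$ of Theorem \ref{A} is a uniform vanishing theorem for periods of cusp forms, of the kind first found in \cite{AGR}.
\item For affine $X$ and a generic symmetry, $\check L$ is the smallest Levi subgroup containing the dual group of $X$, by the description of automorphisms in \cite{Kn96}. We do not use this fact.
\item Theorem \ref{A} does not evaluate the period of $Y$, and it says nothing when $L=G$. Many such periods are known to be Eulerian on cusp forms; see \cite{Loh}. We compute Euler products only for the table above, and we do not study the period at its poles in $\lambda$.
\end{itemize}
\end{rmk}

\subsection{Ideas of the proofs and organization of the article}

Let $I(\tau)$ be the period of $E$ against the translate of $\Phi$ by $e^\tau\in\Gm$. The generator of the symmetry is integral over the centre of the enveloping algebra, as in Knop's work \cite{Kn94}. So $I$ is an exponential polynomial.

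We then expand $I$ as $\tau\to+\infty$ and as $\tau\to-\infty$. The terms are periods of constant terms of $E$ over the fixed loci of cocharacters $\nu$ of $G\times\Gm$. Their exponents are shifted by $+\Delta(\nu)$ at one end and by $-\Delta(\nu)$ at the other, for an explicit function $\Delta$. The temperedness of $L^2(X(\CC))$ gives $\Delta\ge0$. Since both expansions are exact, only terms with $\Delta(\nu)=0$ survive. A dimension estimate in the affine Grassmannian then isolates $\nu_0$.

The comparison of the two ends is modelled on the rigidity theorem of Atiyah and Hirzebruch \cite{AH}. The passage from $X$ to $Y$ is a form of hyperbolic localization \cite{Br}. The dimension estimate follows Mirkovi\'c and Vilonen \cite{MV}, whose method was applied to spherical varieties in \cite{SW}. Our regularization is in the tradition of \cite{JLR,IY,Zy}, and is closest to the asymptotically finite functions of Sakellaridis \cite{Sa16}. Removing exponents by a central operator is an idea of Kudla and Rallis \cite{KR}.

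Section 2 contains preliminaries. Section 3 determines the asymptotics of theta series and defines the period. Sections 4 and 5 prove Theorems \ref{A} and \ref{B}.

\section{Notation and preliminaries}

\subsection{General notation}

Let $F$ be a number field with ad\`ele ring $\A$, and let $\psi$ be a nontrivial character of $F\bs\A$. Let $G$ be split, connected and reductive, with Borel subgroup $B=TN$, Weyl group $W$ and standard maximal compact subgroup $K\subset G(\A)$. We write $[G]=G(F)\bs G(\A)$, and $[G]_P=M(F)N_P(\A)\bs G(\A)$ for $P=MN_P$. Measures are compatible with the Iwasawa decompositions, and unipotent groups have covolume one.

Put a $W$-invariant Euclidean norm on $\fa=X_*(T)\otimes\R$, and let $\fa^+$ be the closed dominant chamber. For $y\in\fa$, let $e^y\in T(F_\infty)$ be the usual element with $H_B(e^y)=y$. For $\mu\in\fa$, let $P_\mu=L_\mu N_\mu$ be the parabolic subgroup on whose Lie algebra $\mu$ has weights $\ge0$. For an ad\`elic vector $w$ we put $\hgt(w)=\prod_v|w|_v$ and $\|w\|=\prod_v\max(1,|w|_v)$.

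Let $P=MN_P$ be standard, and let $\pi$ be a cuspidal representation of $M(\A)$ trivial on $A_M^\infty$. Let $E=E(\varphi,\lambda)$, with $\lambda\in\fa_{M,\CC}^*$, be an Eisenstein series induced from $\pi$ \cite{MW,BL}. We call $\lambda$ \emph{general} if it avoids a suitable countable union of hypersurfaces. For a standard $Q=LN_Q$, let $W(P;Q)$ be the set of minimal representatives of the cosets $W_Lw$ with $wMw^{-1}\subset L$. It is in bijection with $(\check G/\check L)^{\check M}$. The constant term of $E$ is
\begin{equation}\label{ct}
E_Q=\sum_{w\in W(P;Q)}E_w,\qquad E_w=E^Q(M(w,\lambda)\varphi,w\lambda).
\end{equation}
For $y\in\fa_L\subset w\fa_M$ we have $E_w(e^yg)=e^{\langle w\lambda+\rho,y\rangle}E_w(g)$.

A function of $y\in\fa$ is \emph{negligible} if it is $O(e^{-A|y|})$ for every $A$. For $\mu\ne0$ we write $u\sim_\mu u'$ if $u-u'$ is negligible on an open cone containing $\mu$. For functions on $G(\A)$, the relation $\phi\sim_\mu\phi'$ means the same for $y\mapsto(\phi-\phi')(e^yg)$, locally uniformly in $g$.

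\begin{lemma}\label{approx}
Let $\bG=\Gamma\rtimes G$, where $\Gamma$ is a representation of $G$, and define $\bL_\mu,\bN_\mu\subset\bG$ as above. If $\phi$ is a smooth function of uniform moderate growth on $\bN_\mu(F)\bs\bG(\A)$, then $\phi\sim_\mu\int_{[\bN_\mu]}\phi(n\,\cdot)\,dn$.
\end{lemma}
\begin{proof}
For $g$ in a compact set, $n\mapsto\phi(ne^yg)$ factors through a compact connected nilmanifold independent of $y$. For $y$ in a small cone around $\mu$, its invariant derivatives of order $k$ are $O(e^{(r-k\epsilon)|y|})$, with $r$ and $\epsilon>0$ independent of $k$. A function differs from its mean by at most a constant times the supremum of its first derivatives. These derivatives have mean zero, so the bound can be iterated $k$ times.
\end{proof}

\subsection{Varieties and theta series}\label{data}

A \emph{datum} for $G$ consists of:
\begin{itemize}
\item an $\mathfrak{sl}_2$-triple $(\mathsf e,\mathsf h,\mathsf f)$ in $\fg$, possibly zero, with its grading $\fg=\bigoplus\fg_j$;
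\item a split connected reductive subgroup $H$ centralizing the triple;
\item an $H$-stable Lagrangian $\mathfrak y\subset\fg_1$, and a representation $V$ of $H$.
\end{itemize}
Put $U=\exp(\mathfrak y\oplus\fg_{\ge2})$ and $X=V\times^{HU}G$. Here $U$ acts trivially on $V$, and $G$ acts on $X$ on the right. Let $x_0=[0,1]$, and let $G_0$ be the centralizer of $\mathsf h$. We take a maximal torus $T_H\subset T$ of $H$, with Weyl group $W_H$, and put $\fa^H=X_*(T_H)\otimes\R$.

Let $e_0$ generate the line $\wedge^d\fg_{\ge1}\subset\wedge^d\fg$, where $d=\dim\fg_{\ge1}$. It is fixed by $HU$, because each $\fg_j$ is a self-dual $H$-module. Define
$$p:X\to\wedge^d\fg\smallsetminus0,\qquad p[v,g]=\Ad(g^{-1})e_0.$$
The image is a highest weight orbit, so it is closed. The fibre is the affine variety $(V\oplus\fg_1/\mathfrak y)\times^HG_0'$, where $G_0'$ is the stabilizer of $e_0$ in $G_0$. So $p$ is an affine morphism, and $X$ and $HU\bs G$ are quasi-affine.

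Every representation of a subgroup with quasi-affine quotient is both a submodule and a quotient of representations of the ambient group. Write $V=\Gamma/\Gamma_0$ with $\Gamma$ a representation of $G$. Then
$$X=\bH\bs\bG,\qquad\bG=\Gamma\rtimes G,\qquad\bH=\Gamma_0\rtimes HU.$$
Since $p$ is affine, $X$ embeds equivariantly in a representation $\Omega=\Omega'\oplus\wedge^d\fg$ of $\bG$ as a closed subvariety of $\{p\ne0\}$.

Let $\mathsf T=\operatorname{Lie}\bG/\operatorname{Lie}\bH$. For $\kappa\in X^*(H)\otimes\R$, let $\xi$ be the character of $[\bH]$ that equals $1$ on $\Gamma_0$, $\psi(\langle\mathsf f,\log u\rangle)$ on $U$, and $|\det_{\mathsf T}|^{-1/2}|\kappa|$ on $H$. Let $\cS(X,\kappa)$ be the space of left $\xi$-equivariant functions on $\bG(\A)$ that are Schwartz modulo $\bH(\A)$. Its basic vector at a finite place $v$ is supported on $\bH(F_v)\bG(\cO_v)$. The space $\cS(X)=\cS(X,0)$ consists of half-densities. Put
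$$\Theta_\Phi(g)=\sum_{\gamma\in\bH(F)\bs\bG(F)}\Phi(\gamma g).$$

There is a positive $|\xi|$-equivariant function $\omega(g)=\prod_i\hgt(w_ig)^{-c_i}$, where $c_i\ge0$ and the $w_i$ are $\bH$-eigenvectors in representations of $\bG$. The Schwartz condition says that all right derivatives $D\Phi$, divided by $\omega$, decrease rapidly on $X(\A)$. Heights of nonzero rational vectors are bounded below. Hence there is an $r$ such that, for all $D$ and $A$,
\begin{equation}\label{bound}
|D\Phi(\gamma g)|\ll\|g\|^r\,\|x_0\gamma g\|^{-A}\qquad(\gamma\in\bG(F),\ g\in\bG(\A)),
\end{equation}
where the last norm is taken in $\Omega$. In particular, every subsum of $\Theta_\Phi$ has uniform moderate growth.

\subsection{Regularized integrals}

A function $u$ on a Euclidean space is \emph{summable} if $\cD*u$ is integrable for some finitely supported complex measure $\cD$ of total mass one. We then put $\int^*u=\int\cD*u$. Since convolutions commute, this is independent of $\cD$, linear and translation invariant.

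A locally bounded measurable function $u$ is \emph{asymptotically finite} if there is a finite arrangement of hyperplanes, with intersection zero, that has the following property. For each nonzero face $C$ there is a finite sum $u_C$ of locally bounded eigenfunctions of the translations by the span $\langle C\rangle$, such that $u\sim_\mu u_C$ for all $\mu\in C$. We write the eigencharacters as $e^{a}$, and call the linear forms $a$ on $\langle C\rangle$ the \emph{exponents}.

An eigenfunction with exponent $a\ne0$ is killed by $(\delta_{-y}-e^{a(y)}\delta_0)/(1-e^{a(y)})$ for suitable $y$. So if no exponent is zero, some $\cD$ kills every $u_C$. Then $\cD*u$ is negligible, by compactness of the sphere, and $u$ is summable.

\begin{lemma}\label{push}
Let $u(y,\tau)$ be asymptotically finite on $\fa\times\R$. Suppose that no exponent of a face $C$ vanishes identically on $\langle C\rangle\cap\fa$, whenever this space is nonzero. Then, as $\tau\to\pm\infty$, the difference
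$$\int^*u(y,\tau)\,dy-\sum_C\int^*u_C(y,\tau)\,dy$$
is negligible, where $C$ runs through the faces of the form $\R_{>0}(\mu,\pm1)$. All these integrals exist, as do those of the eigencomponents of these $u_C$.
\end{lemma}
\begin{proof}
The faces with $\langle C\rangle\cap\fa=0$ are the rays $\R_{>0}(\mu,\pm1)$. Choose $\cD$, supported in $\fa$, that kills $u_C$ for all other faces. Replace $u$ and the $u_C$ by their convolutions with $\cD$. Now $u$ is negligible outside arbitrarily thin cones around these rays.

For $C=\R_{>0}(\mu,1)$, write $u_C(y,\tau)=\sum_je^{a_j\tau}v_j(y-\tau\mu)$ with distinct $a_j$. For small $\epsilon$, the function $u_C$ is negligible on the region $\epsilon\tau\le|y-\tau\mu|\le2\epsilon\tau$, because $u$ and $u-u_C$ are. Fix a large $y'=y-\tau\mu$, and let $\tau$ vary over a unit interval within this region. Linear independence of the $e^{a_j\tau}$ shows that each $v_j(y')$ is negligible. Thus the integral of $u_C(\cdot,\tau)$ outside the cone $|y-\tau\mu|\le\epsilon\tau$ is negligible, and so is the integral of $u-u_C$ inside it. The negative rays are treated in the same way.
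\end{proof}

For a standard $Q=LN_Q$, let $\mathfrak S_Q$ be the set of $g$ with $\langle\alpha,H_B(g)\rangle\ge-c$ for all simple roots $\alpha$ of $L$, where $c$ is large and fixed. Let $m_Q(g)$ be the number of $\gamma\in B(F)\bs Q(F)$ with $\gamma g\in\mathfrak S_Q$. It is positive and bounded. For a function $\phi$ on $[G]_Q$ put
$$u^Q_\phi(y)=1_{\mathfrak S_Q}(e^y)\,e^{-2\langle\rho,y\rangle}\int_{[B]^1\times K}\frac{\phi}{m_Q}(be^yk)\,db\,dk,\qquad\int^*_{[G]_Q}\phi=\int^*u_\phi^Q .$$
If $\phi$ is integrable, this is its integral.

Let $\mu\in\fa^+$ and $Q=P_\mu$, and let $g\in\mathfrak S_Q$ have $H_B(g)$ large and in a small cone around $\mu$. By reduction theory, $\gamma g\in\mathfrak S_G$ forces $\gamma\in Q(F)$. Conversely, if $\gamma\in Q(F)$ and $\gamma g\in\mathfrak S_Q$, then $H_B(\gamma g)-H_B(g)$ is bounded, so $\gamma g\in\mathfrak S_G$. Thus $m_G(g)=m_Q(g)$. For $\phi$ on $[G]$ and $\phi'$ on $[G]_Q$ we obtain
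\begin{equation}\label{red}
\phi\sim_\mu\phi'\quad\Longrightarrow\quad u_\phi^G\sim_\mu u^Q_{\phi'}.
\end{equation}
For $\mu\notin\fa^+$ we have $u_\phi^G\sim_\mu0$.

\section{Asymptotics of theta series}

\subsection{Statements of the main results}

In this section the datum is arbitrary. For $\nu\in\fa^H$, the component of the fixed locus of $\nu$ through $x_0$ is
$$Y_\nu=x_0\bL_\nu=V^\nu\times^{H^\nu U^\nu}L_\nu .$$
It is the variety of a datum for $L_\nu$. Let $\chi$ run through the weights of $\mathsf T$, with multiplicity, and $\alpha$ through the roots of $G$. Put
\begin{equation}\label{Delta}
\begin{aligned}
\kappa_\nu&=\tfrac12\sum_\chi\sgn(\chi(\nu))\chi-\tfrac14\sum_\alpha\sgn(\alpha(\nu))\alpha\ \in X^*(H^\nu)\otimes\R,\\
\Delta(\nu)&=\kappa_\nu(\nu)=\tfrac12\sum_\chi|\chi(\nu)|-\tfrac14\sum_\alpha|\alpha(\nu)| .
\end{aligned}
\end{equation}
For $\Phi\in\cS(X,\kappa)$ define
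$$\Phi_\nu(g)=\int_{(\bH\cap\bN_\nu)(\A)\bs\bN_\nu(\A)}\Phi(ng)\,dn,\qquad\Theta^\nu_\Phi(g)=\sum_{\gamma\in(\bH\cap\bL_\nu)(F)\bs\bL_\nu(F)}\Phi_\nu(\gamma g).$$
The character $\xi$ is trivial on $\bH\cap\bN_\nu$, because $\nu$ contracts this group and fixes $\xi$. The integral converges because unipotent orbits in $\Omega$ are closed.

\begin{prop}\label{asym}\leavevmode
\begin{enumerate}
\item[(1)] For $k\in K$, the function $\Phi_{\nu,k}(l)=\delta_{P_\nu}(l)^{-1/2}\Phi_\nu(lk)$ lies in $\cS(Y_\nu,\kappa+\kappa_\nu)$. At almost all places, the basic vector goes to the basic vector.
\item[(2)] Suppose that $y\in\fa^H$ is killed by every weight of $\fg\oplus V$ that kills $\nu$. Then $\Theta^\nu_\Phi(e^yg)=e^{\langle\kappa+\kappa_\nu+\rho_{P_\nu},y\rangle}\Theta^\nu_\Phi(g)$.
\item[(3)] For $0\ne\mu\in\fa$ we have $\Theta_\Phi\sim_\mu\sum_\nu\Theta^\nu_\Phi(w_\nu\,\cdot)$. Here $\nu$ runs through $W_H\bs(\fa^H\cap W\mu)$, and $w_\nu\in G(F)$ represents a Weyl element with $w_\nu\mu=\nu$.
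\end{enumerate}
\end{prop}

Fix a faithful self-dual representation of $G$. Let $\varrho(g)$ be the maximum of $\hgt(wg)^{-1}$ over its nonzero rational vectors $w$.

\begin{thm}\label{reg}
For general $\lambda$, the integral $\cP_X^*(E,\Phi)=\int^*_{[G]}E\,\Theta_\Phi$ exists. It is meromorphic in $\lambda$, continuous in $\Phi$, and $G(\A)$-invariant. It is the value at $s=0$ of the meromorphic continuation of $\int_{[G]}E\,\Theta_\Phi\,\varrho^{-s}$.
\end{thm}

\subsection{Proof of Proposition \ref{asym}}

(1) The equivariance follows from a change of variables in $n$. The rest is local. The point $x_0l$ is the weight zero component of $x_0nl$ in $\Omega$, and $x_0\bN_\nu$ is closed in $\Omega$. So $\Phi_{\nu,k}$ and all its derivatives are $O(\|l\|^r\|x_0l\|^{-A})$, with $r$ fixed and $A$ arbitrary. At a finite place the support is bounded in $\Omega$. This is the Schwartz condition if $\mathsf f=0$.

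In general we also need decay as $p(x_0l)\to0$. Write $l=\gamma ul_0k'$, with $\gamma\in\Gamma^\nu$, $u\in\exp\fg_{\ge1}^\nu$, $l_0\in G_0^\nu$ and $k'$ in a maximal compact subgroup. Put $\mathsf f'=\Ad(l_0^{-1})\mathsf f$. Then
$$|p(x_0l)|^{-2}\asymp|\det(l_0|\fg_{\ge1})|^2\asymp\prod_{j\ge1}\big|\det\big((\operatorname{ad}\mathsf f')^j:\fg_j\to\fg_{-j}\big)\big| .$$
So $|p(x_0l)|^{-1}$ is bounded by a power of $|\mathsf f'|$. For $Z\in\fg_2^\nu$, inserting $\exp Z$ between $l_0$ and $k'$ multiplies the value of $\Phi_{\nu,k}$ by $\psi(\langle\mathsf f',Z\rangle)$. As for Whittaker functions, smoothness therefore forces rapid decay in $\mathsf f'$ at infinite places, and bounded support in $\mathsf f'$ at finite places. For the basic vector at almost all $v$, the same argument confines the support to $Y_\nu(\cO_v)$. The value at $1$ is $1$, since the integral points of $x_0\bN_\nu$ form one $\bN_\nu(\cO_v)$-orbit.

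(2) The element $e^y$ is central in $L_\nu$ and acts trivially on $Y_\nu$. So the claim follows from the equivariance in (1).

(3) Both sides depend only on the signs of finitely many weights at $\mu$. For the algebraic arguments we may therefore take $\mu$ to be a cocharacter. Let $\Omega_{\le0}$ be the space of $x\in\Omega$ for which $x_\infty=\lim_{t\to\infty}x\mu(t)$ exists. If $x\in\Omega(F)$ is not in $\Omega_{\le0}$, the product formula gives $\|xe^y\|\gg e^{\epsilon|y|}$ on a cone around $\mu$. By \eqref{bound}, such points contribute negligibly to $\Theta_\Phi$. The remaining sum is left $\bN_\mu(F)$-invariant, so Lemma \ref{approx} gives
\begin{equation}\label{orbits}
\Theta_\Phi(g)\sim_\mu\sum_{x=x_0\gamma}\ \int_{\bN_{\mu,x}(F)\bs\bN_\mu(\A)}\Phi(\gamma ng)\,dn .
\end{equation}
Here $x$ runs through the $\bN_\mu(F)$-orbits in $x_0\bG(F)\cap\Omega_{\le0}$, and $\bN_{\mu,x}$ is the stabilizer. A term vanishes unless $\xi$ is trivial on $\gamma\bN_{\mu,x}(\A)\gamma^{-1}$.

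We claim that this condition implies $x_\infty\in X$, that is, $p(x_\infty)\ne0$. After conjugating $\mu$ by $G(F)$ we may assume that $x=[v,1]$. The condition then gives $\mathsf f\perp\fg_{\ge2}\cap\operatorname{Lie}N_\mu$. Conjugating $\mu$ by $N_\mu$ affects neither this nor the vanishing of $\lim\Ad(\mu(t)^{-1})e_0$. Any two parabolic subgroups share a maximal torus, so we may assume that $\mu$ preserves the filtration $\fg_{\ge j}$. It acts on the graded pieces, and $\mathsf f$ has only weights $\ge0$. The isomorphism $(\operatorname{ad}\mathsf f)^j:\fg_j\to\fg_{-j}$ does not lower weights. Hence
$$\operatorname{tr}(\mu|\fg_j)\le\operatorname{tr}(\mu|\fg_{-j})=-\operatorname{tr}(\mu|\fg_j)\qquad(j\ge1).$$
So $\Ad(\mu(t)^{-1})e_0=t^me_0$ with $m\ge0$, which proves the claim.

The points of $X$ that tend to $x_\infty$ form an affine space. Since $X$ is homogeneous, the orbit $x_\infty\bN_\mu$ is open in this space. It is also closed, being a unipotent orbit. Unipotent groups have trivial Galois cohomology, so $x\in x_\infty\bN_\mu(F)$. Thus \eqref{orbits} is a sum over the fixed points of $\mu$ in $x_0\bG(F)$.

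If $x_0\gamma$ is fixed, then $\gamma\mu\gamma^{-1}$ is a cocharacter of $\bH$. It is $\bH(F)$-conjugate to some $\nu\in\fa^H\cap W\mu$, unique modulo $W_H$. Then $\gamma\in\bH(F)\bL_\nu(F)w_\nu$. Grouping the fixed points by $\nu$ gives (3). \qed

\subsection{Proof of Theorem \ref{reg}}\label{pfreg}

Choose a $W$-stable rational arrangement in $\fa$ that contains the kernels of the nonzero weights of $\fg\oplus\Gamma$, and in which $\fa^H$ is an intersection of hyperplanes. Let $C\subset\fa^+$ be a nonzero face, $\mu\in C$ and $Q=P_\mu$. By Lemma \ref{approx}, Proposition \ref{asym} and \eqref{red}, the function $u=u^G_{E\Theta_\Phi}$ is asymptotically finite, with
\begin{equation}\label{uC}
u_C=\sum_\nu\sum_{w\in W(P;Q)}u^Q_{E_w\cdot\Theta^\nu_\Phi(w_\nu\cdot)} .
\end{equation}
The exponent of the term $(\nu,w)$ takes at $\mu$ the value
\begin{equation}\label{expo}
\langle w\lambda,\mu\rangle+\Delta(\nu)+\kappa(\nu).
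\end{equation}
Since $\langle C\rangle\subset w\fa_M$, no exponent is zero for general $\lambda$. So $u$ is summable. The measure $\cD$ can be chosen meromorphic in $\lambda$. All estimates are locally uniform in $\lambda$, after clearing the poles of the Eisenstein series, and are controlled by seminorms of $\Phi$. This gives meromorphy and continuity.

If a rational vector $w$ has a nonzero component of weight $\chi$, then $\hgt(we^yg)\gg e^{\chi(y)}$. So $\varrho(e^yg)\asymp\max_\chi e^{-\chi(y)}$. For large $y$ near the direction $\mu$, the maximum defining $\varrho$ is attained in the lowest weight space of $\mu$, which $N_\mu$ fixes. Refine the arrangement by the differences of the weights $\chi$. Then multiplication by $\varrho^{-s}$ preserves asymptotic finiteness and shifts the exponents linearly in $s$. Hence $\int^*E\Theta_\Phi\varrho^{-s}$ is meromorphic in $s$ and, for general $\lambda$, regular at $0$. For $\operatorname{Re}s$ large it is a convergent integral. The same holds for every right translate of $\varrho$, which proves invariance. \qed

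\section{Descent of the period}

\subsection{Statements of the main results}

Put $G^\sharp=G\times\Gm$. A \emph{symmetry} of a datum is an extension of it to a datum for $G^\sharp$, with the same triple, $\mathfrak y$ and $V$, whose group fits into an exact sequence $1\to H\to H^\sharp\to\Gm\to1$. This sequence splits. So the two data have the same $X$ and the same $\cS(X)$, and $\Theta_\Phi$ extends to $[G^\sharp]$. We apply Section 3 to $G^\sharp$, and we write elements of $\fa^{H^\sharp}\subset\fa\times\R$ as $\nu=(\mu,k)$.

Assume that $X$ has maximal rank. Take $x\in x_0\bG(F)$ in the open $B$-orbit. Its stabilizer in $B\times\Gm$ is one-dimensional and finite over $\Gm$, so its identity component is a split torus. Conjugating this torus into $T_{H^\sharp}$ gives a rational point $\nu_0=(\mu_0,1)\in\fa^{H^\sharp}$. The torus acts on $T_xX$ as it does on $\operatorname{Lie}B$, so
$$\Delta(\nu_0)=0 .$$
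We now choose the standard Borel subgroup inside $Q=P_{\mu_0}=LN_Q$, and we regard $Y=Y_{\nu_0}$ as the variety of a datum for $L$. Put $E_{w,k}(l)=\delta_Q(l)^{-1/2}E_w(lk)$. This is a cuspidal Eisenstein series on $L$.

\begin{thm}\label{descent}
For every $P$, $\pi$, $\varphi$ and every $\Phi\in\cS(X)$, we have an identity of meromorphic functions of $\lambda$,
$$\cP_X^*(E,\Phi)=\sum_{w\in W(P;Q)}\int_K\cP_Y^*(E_{w,k},\Phi_{\nu_0,k})\,dk .$$
Translating $\Phi$ by $e^\tau\in\Gm(F_\infty)$ multiplies the term of $w$ by $e^{\tau\langle w\lambda,\mu_0\rangle}$.
\end{thm}

The proof rests on two propositions. Let $\partial$ be the standard generator of $\operatorname{Lie}\Gm$. We identify the centre of the enveloping algebra with $\operatorname{Sym}(\mathfrak t)^W$.

\begin{prop}\label{ode}
For each embedding $F\to\CC$ there is a constant $c$ such that $R=\prod_{w\in W}(\partial+w\mu_0-c)$, acting through this embedding, annihilates $\cS(X)$.
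\end{prop}

\begin{prop}\label{positive}
The function $\Delta$ is nonnegative on $\fa^{H^\sharp}$. If $\nu=(\mu,1)$ is rational, $\Delta(\nu)=0$ and $|\mu|\le|\mu_0|$, then $\nu\in W_H\nu_0$.
\end{prop}

\subsection{Proof of Proposition \ref{ode}}

We work over $\CC$. If $xB$ is open, then $T_xX=\operatorname{Lie}B$. So each $\theta\in\mathfrak t^*$ defines a covector $\theta_x\in T^*_xX$.

\begin{lemma}\label{covector}
For regular $\theta$, the moment image of $\theta_x$ is conjugate to $\theta$, and $\theta_x$ has finite stabilizer in $G$. The $G$-translates of these covectors are dense in $T^*X$.
\end{lemma}
\begin{proof}
The moment image restricts to $\theta$ on $\operatorname{Lie}B$, so it is $N$-conjugate to $\theta$. Its centralizer is therefore contained in $B$, where $x$ has finite stabilizer. It follows that $(g,\theta)\mapsto\theta_xg$ has finite fibres for regular $\theta$. Finally, $\dim G+\dim T=2\dim B=\dim T^*X$.
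\end{proof}

Choose $x=x_0\gamma$ in the open orbit so that it is fixed by $(\mu',1)$, with $\mu'\in W\mu_0$. The map $(h,b)\mapsto h\gamma b$ from $\bH\times B$ to $\bG$ is a local isomorphism. So for each $\theta$ there is a holomorphic germ $f_\theta(h\gamma b)=\xi(h)b^\theta$ at $\gamma$. Here $\xi$ denotes the local holomorphic character belonging to the chosen embedding. The centre of the enveloping algebra acts on $f_\theta$ through $\theta+\rho$. The element $\partial+\mu'$ acts by a constant independent of $\theta$. Thus, for a suitable $c$, the operator $R$ kills every $f_\theta$.

Now $R$ is a $G$-invariant twisted differential operator on $X$. Apply it to $f_{m\theta}$ and let $m\to\infty$. This shows that its principal symbol vanishes at every $\theta_x$. By Lemma \ref{covector} the symbol is zero, so $R=0$. \qed

\subsection{Proof of Proposition \ref{positive}}

\subsubsection{Reduction to the affine case}\label{reduction}
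Put $X_0=(V\oplus\fg_1/\mathfrak y)\times^HG_0$. Then $X$ contains $X_0\times\exp\fg_{<0}$ as an open subset. So $X_0$ has maximal rank for $G_0$, with the same $\nu_0$. It also has the same $\Delta$, because the contribution of $\fg_{<0}$ to the first sum in \eqref{Delta} cancels that of $\fg_{\ne0}$ to the second. We may therefore assume that $X=V\times^HG$. In this case
\begin{equation}\label{convex}
\Delta(\nu)=\rho^+(\mu)+\tfrac12\sum_{\chi\text{ in }V}|\chi(\nu)|-\tfrac12\sum_{\alpha\text{ in }\mathfrak h}|\alpha(\nu)|,\qquad\rho^+(\mu)=\max_{w\in W}\langle\rho,w\mu\rangle .
\end{equation}
We work over $\CC$. By homogeneity and continuity, we may take $\nu=(\mu,k)$ to be a cocharacter.

\subsubsection{Temperedness}
We use two results about a complex semisimple group $G'$.
\begin{itemize}
\item If $H'\subset G'$ is a connected closed complex subgroup and $\mathfrak h'^\perp$ contains a regular element, then $L^2(H'\bs G')$ is tempered \cite[Theorem 1.2]{BK}.
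\item In a tempered representation, vectors fixed by a maximal compact subgroup satisfy $|\langle g\phi_1,\phi_2\rangle|\le\Xi(g)\|\phi_1\|\|\phi_2\|$, where $\Xi$ is Harish-Chandra's function \cite{CHH}.
\end{itemize}
Take $G'$ to be the derived group of $G$. By Lemma \ref{covector}, the first result applies to each $G'$-orbit in the open $G$-orbit of $X$, after passing to a finite cover. So $L^2(X(\CC))$ is tempered for $G'$. The centre of $G^\sharp$ acts unitarily, so the second estimate holds for all $g\in G^\sharp(\CC)$.

Let $K_0$ be a maximal compact subgroup of $G(\CC)$. Let $\phi\ge0$ be a continuous, compactly supported, $K_0$-invariant half-density that is positive at $x_0$. The map $(v,Z)\mapsto[v,\exp Z]$, on $V\oplus\mathfrak h^\perp$, linearizes $\nu$ near $x_0$. Let $\mathcal U$ be a small polydisc in weight coordinates, and put $\mathcal U_t=\mathcal U\cap\mathcal U\nu(t)^{-1}$. Write $|t|=t\bar t$ and let $|t|\to\infty$. For every $\epsilon>0$,
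$$|t|^{-\frac12\sum_{\mathsf T}|\chi(\nu)|}\ll\big\langle\nu(t)\phi,\ \phi\,1_{\mathcal U_tK_0}\big\rangle\ll|t|^{-\rho^+(\mu)+\epsilon}\operatorname{vol}(\mathcal U_tK_0)^{1/2}.$$
The lower bound comes from integrating over $\mathcal U_t$ alone. This proves $\Delta(\nu)\ge0$.

Let $V^+$ be the space of $v$ for which $v\nu(t)$ has a limit as $t\to\infty$. Suppose that $V^+$ misses the open $G$-orbit. Then $\mathcal U_tK_0$ lies in a fixed compact set, within distance $O(|t|^{-1/2})$ of the complement of this orbit. Its volume is then $O(|t|^{-c})$ for some $c>0$, and so $\Delta(\nu)>0$.

From now on assume $\Delta(\nu)=0$ and $k>0$. Put $\cO=\CC[[t]]$ and $\mathcal K=\CC((t))$. Applying the last paragraph to $-\nu$, we find $v\in V$ such that $v\nu(t)\in V(\cO)$ and $x=[v,1]$ lies in the open $G$-orbit.

\subsubsection{A lower bound for the norm}
We show that $|\mu|\ge k|\mu_0|$. In this step, choose $B=TN$ so that $xB$ is open and $x$ is fixed by $(\mu',1)\in\fa\times\R$. Then $|\mu'|=|\mu_0|$.

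In the affine Grassmannian of $H^\sharp$, the orbit of $\nu(t)$ under $H^\sharp(\cO)$ is smooth of dimension $\frac12\sum_{\mathfrak h}|\alpha(\nu)|$. Near $\nu(t)$, the condition $vh\in V(\cO)$ on a point $h$ of this orbit consists of $\sum_V\max(0,-\chi(\nu))$ equations. Let $\Lambda$ be the closure of a component through $\nu(t)$ of the set of solutions. It is projective, and $vh\in V(\cO)$ for all $h\in\Lambda$. Put $\eta=\sum_V\chi(\nu)$. By \eqref{convex},
\begin{equation}\label{dim}
\dim\Lambda\ge\rho^+(\mu)+\eta/2 .
\end{equation}

Regard $\Lambda$ as a subvariety of the Schubert variety of $\nu$ in the affine Grassmannian of $G^\sharp$. Let $S_\theta$ be the $N(\mathcal K)$-orbit of $t^{(\theta,k)}$. We use the following facts from \cite[Proposition 3.1 and Theorem 3.2]{MV}. The closure of $S_\theta$ is $\bigcup_{\theta'\le\theta}S_{\theta'}$. Its boundary is a hyperplane section in a projective embedding. Finally, $S_\theta$ meets the Schubert variety only if $\theta$ lies in the convex hull of $W\mu$.

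The generic point of $\Lambda$ lies in some $S_\theta$ with $\langle\rho,\theta\rangle\le\rho^+(\mu)$. Intersect $\Lambda$ with the boundary and take a component. This lowers the dimension by one, and lowers $\langle\rho,\theta\rangle$ by at least one. After $\dim\Lambda$ steps we find a point $h\in\Lambda\cap S_\theta$ with
\begin{equation}\label{low}
\langle\rho,\theta\rangle\le\rho^+(\mu)-\dim\Lambda\le-\eta/2 .
\end{equation}

Write $hG^\sharp(\cO)=\beta G^\sharp(\cO)$, with $h\in H^\sharp(\mathcal K)$ and $\beta\in N(\mathcal K)t^{(\theta,k)}$. Then $x'=x\beta$ lies in $X(\cO)$. Consider the tangent map of the $B$-action,
$$J_{x'}:\operatorname{Lie}B\otimes\cO\to T_{x'}X,\qquad J_{x'}=\beta_*\circ J_x\circ\Ad(\beta).$$
The determinant of $\beta_*$ has the same valuation as that of $h_*$, which is the valuation of $\det(h|V)$. This equals $\eta$, since $\Lambda$ is connected. So $\det J_{x'}$ has valuation $\eta+2\langle\rho,\theta\rangle$. This is nonnegative, and hence zero by \eqref{low}.

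Thus $x'$ is an $\cO$-point of the open $B$-orbit. The map $B\to xB$ is finite \'etale, so $x'\in xB(\cO)$. Therefore $\beta$ lies in the stabilizer of $x$ modulo $B(\cO)$, and $\theta=k\mu'$. So $k\mu'$ lies in the convex hull of $W\mu$, and $|\mu|\ge k|\mu_0|$.

\subsubsection{Uniqueness}
Let $\nu=(\mu,1)$ be as in the proposition. Move $\nu$ and $\nu_0$ into the same closed Weyl chamber of $H^\sharp$. By \eqref{convex}, $\Delta$ is convex on this chamber, so it vanishes at the midpoint of $\nu$ and $\nu_0$. If $\nu\ne\nu_0$, then $|\frac12(\mu+\mu_0)|<|\mu_0|$. This contradicts the previous step. \qed

\subsection{Proof of Theorem \ref{descent}}

Fix a general $\lambda$. The exponents below belong to a finite set of affine functions of $\lambda$, and we may assume that distinct functions take distinct values. Let $I(\tau)$ be the period of $E$ against the translate of $\Phi$ by $e^\tau$.

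The derivative in $\tau$ acts on $\Phi$ as the average of the operators $\partial$ over the embeddings $F\to\CC$. By Theorem \ref{reg} we can move central elements from $\Phi$ to $E$, where they act by scalars. So Proposition \ref{ode} shows that $I$ is an exponential polynomial. Its exponents are affine functions of $\lambda$ whose linear parts are, up to sign, orthogonal projections to $\fa_M$ of averages of elements of $W\mu_0$. In particular,
\begin{equation}\label{norm}
\text{the linear part of each exponent of $I$ has norm at most }|\mu_0| .
\end{equation}

Next apply \S\ref{pfreg} to $G^\sharp$, keeping the last variable in $\R_{>0}$. Refine the arrangement so that $\nu_0$ spans a face. We obtain an asymptotically finite function $u$ on $\fa\times\R$ with $I(\tau)=\int^*u(y,\tau)\,dy$. For each term of \eqref{uC} we have $\langle C\rangle\cap\fa\subset w\fa_M$, so Lemma \ref{push} applies. An exponential polynomial that is negligible at one end is zero. By \eqref{expo} and translation invariance, we therefore have two exact formulas:
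$$I(\tau)=\sum_{\nu,w}c^+_{\nu,w}\,e^{\tau(\langle w\lambda,\mu\rangle+\Delta(\nu))}=\sum_{\nu,w}c^-_{\nu,w}\,e^{-\tau(\langle w\lambda,\mu\rangle+\Delta(\nu))}.$$
In the first sum, $(\mu,1)$ spans a face with $\mu\in\fa^+$, the point $\nu\in\fa^{H^\sharp}$ is conjugate to it and taken modulo $W_H$, and $w\in W(P;P_\mu)$. The second sum is the same with $(\mu,-1)$. The coefficients are
$$c^\pm_{\nu,w}=\int^*_{[G]_{P_\mu}}E_w(g)\,\Theta_\Phi^\nu(w_\nu g)\,dg .$$
Each exists, by Proposition \ref{asym}(1) and Theorem \ref{reg} for $Y_\nu$.

By Proposition \ref{positive}, the constant parts of the exponents are $\ge0$ in the first sum and $\le0$ in the second. So every exponent of $I$ has constant part zero. In the first sum the linear part is $w^{-1}\mu\in\fa_M$, which has norm $|\mu|$. The two conditions
$$\Delta(\nu)=0,\qquad|\mu|\le|\mu_0|$$
thus depend only on the exponent. By \eqref{norm}, the terms that violate one of them add up to zero. By Proposition \ref{positive}, the remaining terms are exactly those with $\nu=\nu_0$. Hence
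$$I(\tau)=\sum_{w\in W(P;Q)}e^{\tau\langle w\lambda,\mu_0\rangle}\int^*_{[G]_Q}E_w\,\Theta_\Phi^{\nu_0}.$$
The Iwasawa decomposition identifies the last integral with $\int_K\cP_Y^*(E_{w,k},\Phi_{\nu_0,k})\,dk$. \qed

\subsection{Recognizing the fixed locus}

\begin{lemma}\label{criterion}
Let $X=V\times^HG$ have a symmetry, and suppose $\dim X=\dim B$. Let $\nu=(\mu,1)\in\fa^{H^\sharp}$ be rational, and suppose that $Y_\nu$ has maximal rank for $L_\mu$. Then $X$ has maximal rank and $\nu\in W_H\nu_0$.
\end{lemma}
\begin{proof}
Embed $T^*Y_\nu$ in $T^*X$ as the $\nu$-fixed covectors along $Y_\nu$. By Lemma \ref{covector}, a generic one has a moment image that is regular semisimple in $\fg$. Its stabilizer in $G$ lies in $L_\mu$, and so is finite. The map $T^*Y_\nu\times^{L_\mu}G\to T^*X$ is generically finite, and hence dominant by dimension. So $G$ has finite generic stabilizer on $T^*X$. By \cite[\S8]{Kn90}, this implies that $B$ has finite generic stabilizer on $X$. Thus $X$ has maximal rank.

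A generic covector is now fixed by a conjugate of $\nu$ and, by Lemma \ref{covector}, by a conjugate of $\nu_0$. Its stabilizer in $G^\sharp$ is one-dimensional, so these conjugates coincide. In particular $|\mu|=|\mu_0|$, and $\nu$ and $\nu_0$ are conjugate in $\bH^\sharp$. Hence $\nu\in W_H\nu_0$.
\end{proof}

\section{Evaluation on Eisenstein series}

\subsection{Statement of the main result}

Let $X$ be in the table of \S\ref{results}, and let $\varphi$ and $\Phi$ be factorizable. Let $S$ be a sufficiently large finite set of places. Write the Whittaker function of $E$ as $W_{E,S}\otimes W^{S}$, where $W^S$ is spherical and $W^S(1)=1$.

\begin{thm}\label{euler}
For every $(M,\pi)$ we have an identity of meromorphic functions of $\lambda$,
$$\cP_X^*(E,\Phi)=\sum_{w\in W(P;Q)}\mathcal C_{w,S}(W_{E,S},\Phi_S)\,L^S(1,w\pi_\lambda,\check\fg/\check{\mathfrak l})\,L^S(\tfrac12,w\pi_\lambda,\check V).$$
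The local factors $\mathcal C_{w,S}$ are defined in \eqref{local}, and none of them is identically zero.
\end{thm}

\subsection{The fixed loci}

In every row, $\dim X=\dim B$. We use the following symmetries.
\begin{itemize}
\item In row A, $H^\sharp=\GL_{a+1}\times\GL_b$, mapped to $\Gm$ by the first determinant.
\item In row B, and in row D with $n$ odd, $H^\sharp=\GL_1\times H\subset G$, mapped to $\Gm$ by the first factor.
\item In the other cases $H^\sharp=H\times\Gm$, and $z\in\Gm$ acts on $\std$ by $z^{-1}$.
\end{itemize}
Take $\nu=(\mu,1)$ as in the next table. There $d_i$ is the determinant of the $i$-th factor of $H^\nu$; in row D, $d_2$ is the determinant of the second block of $L$. The last column is computed from
$$\kappa_\nu=\rho_Q-2\rho_{Q\cap H}+\tfrac12\sum_{\chi\text{ in }V}\sgn(\chi(\nu))\chi .$$
\begin{center}
\begin{tabular}{c|ccccc}
&$\mu$&$L$&$H^\nu$&$V^\nu$&$\kappa_\nu$\\ \hline
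A&$(1,0^n)$&$\GL_1\times\GL_n$&$\GL_a\times\GL_b$&$\std$&$\frac12(d_1-d_2)$\\
B&$(1^{a+1},(-1)^b)$&$\GL_{a+1}\times\GL_b$&$\GL_a\times\GL_b$&$\Mat_{a,b}$&$\frac{a-b-1}2d_1+\frac{a-b}2d_2$\\
C&$(1^a,(-1)^b)$&$\GL_a\times\GL_b$&$\GL_a\times\GL_b$&$\Mat_{a,b}\oplus\std_a$&$\frac{a-b-1}2d_1+\frac{a-b}2d_2$\\
D&$(1^a,(-1)^b)$&$\GL_a\times\GL_b$&$\GL_b$&$\std$ or $0$&$\frac12d_2$\\
E&$(1^n)$&$\GL_n$&$\GL_a\times\GL_b$&$\std$&$-\frac12d_1$
\end{tabular}
\end{center}
For example, in row B the three terms are $\frac b2d_1-\frac{a+1}2d_2$, then $-bd_1+ad_2$, and $\frac{a-1}2d_1-\frac{b-1}2d_2$.

In rows B--E we apply $g\mapsto{}^tg^{-1}$ to the first factor of $L$. This dualizes the representation of that factor and changes the sign of $d_1$. By Poisson summation we may also replace a summand of $V^\nu$ by its dual. Then $Y_\nu$ is expressed by two classical varieties of maximal rank.
\begin{itemize}
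\item[(RS)] The group is $\GL_{m'}\times\GL_m$ with $m'-m\in\{0,1\}$, and the subgroup is the diagonal $\GL_m$. The representation is the space of row vectors if $m'=m$, and zero otherwise.
\item[(BF)] The group is $\GL_n$, and the subgroup is $\GL_a\times\GL_b$, placed in the odd and the even positions. The representation is the space of row vectors for the factor containing position $n$. We allow an extra factor $\GL_1$, to which the subgroup maps by $d_1^{-1}$.
\end{itemize}
Rows A and E give (BF), and row D gives (RS). In rows B and C,
\begin{equation}\label{comp}
Y_\nu=(Y_1\times\Mat_{a,b})/\GL_a .
\end{equation}
Here $Y_1$ is of type (RS) with $m=a$, and $\GL_a\times\GL_b$ acts on matrices by $x\mapsto h^{-1}xg$. A Borel subgroup of $\GL_b$ acts freely on the matrices of rank $b$, and the quotient is the flag variety of $\GL_a$. So \eqref{comp} has maximal rank too. By Lemma \ref{criterion}, in every row $X$ has maximal rank and we may take $\nu_0=\nu$.

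\subsection{Unfolding}

In this subsection $(G,H,V)$ is of type (RS) or (BF), and $\kappa$ is arbitrary. Let $\det$ be the determinant of $\GL_{m'}$, respectively $\GL_n$. View $\Phi$ as a function on $V(\A)\times G(\A)$. Let $e\in V$ be the last basis vector, or $0$ if $V=0$. With a Whittaker character trivial on $N\cap H$, put
$$Z(f,\Phi)=\int_{(N\cap H)(\A)\bs G(\A)}W_f(g)\,\Phi(e,g)\,dg .$$

For $\mu\in\fa$ and $c\in\CC$, let $D_{\mu,c}=\prod_w(w\mu-c)$, where $w$ runs through the Weyl group of the complexified Lie algebra of $G(F_\infty)$. This is a central element of the enveloping algebra. Its Harish-Chandra image for a Levi subgroup centralizing $\mu$ is divisible by $\mu-c$. So, for suitable $c$, it kills a given eigenfunction of the left translations $e^{t\mu}$ on the corresponding space $[G]_P$. Call a central element \emph{harmless} if it is a product of elements $D_{\mu,c}$ with $\langle\det,\mu\rangle\ne0$. Its eigenvalue on $\Pi\otimes|\det|^s$ is then a nonzero polynomial in $s$, for every irreducible $\Pi$.

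\begin{prop}\label{unfold}
There is a harmless $D$ such that $\Theta_{D\Phi}$ is rapidly decreasing for all $\Phi$, and
$$\int_{[G]}f\,\Theta_{D\Phi}=Z(f,D\Phi)$$
whenever $f=f_0|\det|^s$, with $f_0$ of uniform moderate growth and $\operatorname{Re}s$ large in terms of this growth.
\end{prop}
\begin{proof}
In the standard coordinates on $\fa^H$, the nonzero weights of $\fg\oplus V$ have the form $y_i-y_j$ or $\pm y_i$. Let $0\ne\nu\in\fa^H$. Choose a nonzero coordinate value of $\nu$, and let $y$ be the indicator vector of the positions where it occurs. Then $y$ satisfies the hypothesis of Proposition \ref{asym}(2), and $\langle\det,y\rangle\ne0$. So a harmless $D$ kills all the $\Theta^\nu_\Phi$. By Proposition \ref{asym}(3), $\Theta_{D\Phi}$ is rapidly decreasing.

Now let $f$ be a Schwartz function on $[G]$. We follow the usual unfolding, as in \cite{BPCZ,Li}, but keep the degenerate terms. Put $m=n$ in case (BF). For $1\le k\le m$, introduce the following objects.
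\begin{itemize}
\item $U_k$ is the unipotent radical of type $(k,1,\dots,1)$ in $\GL_n$, respectively in both factors.
\item $H_k$ is the part of $H$ in the upper left $k\times k$ blocks, and $R_k\subset H_k$ is the stabilizer of the $k$-th basis row vector $e_k$.
\item $f_k$ is the Fourier coefficient of $f$ along $U_k$ for the Whittaker character, and $f_k^0$ is the coefficient for the character with the entries $(k,k+1)$ omitted.
\end{itemize}
Let $Z_k$ be the integral of $f_k\Phi(e,\cdot)$ over $R_k(F)(H\cap U_k)(\A)\bs G(\A)$. Let $Z_k^0$ be the integral of $f_k^0\Phi(e,\cdot)$ over $H_k(F)(H\cap U_k)(\A)\bs G(\A)$, with $e$ replaced by $0$ if $k=m$.

These integrals converge absolutely. Indeed, by \cite[Lemma 2.3.5]{LX}, a Fourier coefficient of $f$ for a character $\ell$ of a unipotent radical satisfies, on the Levi factor $M'$, the bound $\|\Ad^*(x^{-1})\ell\|^{-A'}\|x\|_{[M']}^{-A}\delta(x)^{-cA}$. Here $c>0$ is fixed and $A,A'$ are arbitrary. Apply this to $f$ times the powers of the determinants that cancel $\delta^{-cA}$ on the $k\times k$ blocks. At a point $\operatorname{diag}(h,t_{k+1},\dots,t_m)$ of $H$, the integrand of $Z_k$ is then bounded by a fixed character times
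$$\|h\|_{[H_k]}^{-A}\,\|e_kh\|^{-A'}\prod_{i>k}|t_i|^{A_i}\|t_i\|^{-A'} .$$
Here $A$ and the $A_i$ are as large as we wish, and $A'$ is arbitrary afterwards. This bound is integrable. For $Z_k^0$ the factor $\|e_kh\|^{-A'}$ is absent and is not needed. The remaining integral over $H(\A)\bs G(\A)$ converges because $\Phi$ is Schwartz.

We have $\int f\Theta_\Phi=Z_m+Z_m^0$. This follows by separating the zero vector of $V$, or by expanding along the last column if $V=0$. Next, $H_k(F)$ acts transitively on the nontrivial characters of $[U_k/U_{k+1}]$ that are trivial on $H\cap U_k$, with stabilizer $R_k(F)$. Fourier expansion therefore gives $Z_{k+1}=Z_k+Z_k^0$. Since $Z_1=Z$,
$$\int_{[G]}f\,\Theta_\Phi=Z(f,\Phi)+\sum_{k=1}^mZ_k^0 .$$

The term $Z_k^0$ depends only on the constant term of $f$ along the parabolic subgroup that separates the first $k$ coordinates. Let $\mu_k$ be the cocharacter of scalar matrices in $H_k$. It is central in the Levi factor, and $\langle\det,\mu_k\rangle=k$. A change of variables shows that $Z_k^0$ is an eigenfunctional for left translation of this constant term by $e^{t\mu_k}$. So $Z_k^0$ vanishes on $D_{\mu_k,c}f$ for a suitable $c$. Transposing these operators and enlarging $D$, we obtain the identity for Schwartz functions $f$.

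Finally, let $f_0$ have a fixed order of growth. By the same lemma of \cite{LX}, the integrand of $Z(f_0|\det|^s,\Phi)$ on $T_H$ is bounded by $\prod_i|t_i|^{\operatorname{Re}s}\max(|t_i|,|t_i|^{-1})^r\|t_i\|^{-A'}$, with $r$ fixed. So for $\operatorname{Re}s$ large, both sides of the identity are continuous in $f_0$. The result follows by density of the Schwartz functions \cite[\S2.5]{BPCZ}.
\end{proof}

By Theorem \ref{reg}, replacing $\Phi$ by $D\Phi$ multiplies $\cP^*(E,\Phi)$ and $Z(E,\Phi)$ by the same scalar. It is nonzero for general $\lambda$. Hence $\cP^*(E,\Phi)$ is the meromorphic continuation of the Euler product $Z(E,\Phi)$. The unramified factors are classical \cite{JS,BF}:
\begin{align}
&L(\tfrac12+s,\Sigma_1\times\Sigma_2)&&\text{for (RS), with }\kappa=s\det;\label{RS}\\
&L(\tfrac12+s_1,\Sigma\otimes\eta^{-1})\,L(\tfrac12+s_1+s_2,\Sigma,\wedge^2\otimes\eta^{-1})&&\text{for (BF), with }\kappa=s_1d_1+s_2d_2.\label{BFf}
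\end{align}
Here the representation is $\Sigma_1\boxtimes\Sigma_2$, respectively $\eta\boxtimes\Sigma$, with $\eta=1$ if there is no factor $\GL_1$.

\subsection{Euler decomposition}

We return to the table. Let $\check{\mathfrak u}$ be the nilradical dual to $N_Q$, so that $\check\fg/\check{\mathfrak l}=\check{\mathfrak u}\oplus\check{\mathfrak u}^\vee$.

\begin{prop}\label{Yeuler}
Let $E'$ be a cuspidal Eisenstein series on $L$, in a representation $\Pi$. Then
$$\cP_Y^*(E',\Phi')=Z_S(W_{E',S},\Phi'_S)\,L^S(1,\Pi,\check{\mathfrak u}^\vee)\,L^S(\tfrac12,\Pi,\check V)\qquad(\Phi'\in\cS(Y,\kappa_\nu)).$$
Here $Z_S$ is the meromorphic continuation of a local zeta integral, including a constant from the measures.
\end{prop}
\begin{proof}
Row A is \eqref{BFf} with $(s_1,s_2)=(\frac12,-\frac12)$. Row E is \eqref{BFf} for $\Sigma=\Pi^\vee$, with $(s_1,s_2)=(\frac12,0)$; here $\check{\mathfrak u}=\std\oplus\wedge^2$. Row D is \eqref{RS} for $\Pi_1^\vee\boxtimes\Pi_2$, with $s=\frac12$.

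In rows B and C we use \eqref{comp}. If $n$ is even, put $\Sigma_2=\Pi_2$ and give $Y_1$ the twist $\frac12\det$. If $n$ is odd, put $\Sigma_2=\Pi_2|\det|^{1/2}$ and give $Y_1$ no twist. By continuity, we may assume that $\Phi'$ is the pushforward of $\Phi_1\otimes\phi$, and that $E'$ corresponds to $E_1\otimes E_2\in\Pi_1^\vee\boxtimes\Sigma_2$.

We recall two facts from \cite{HU}. The centre of the enveloping algebra of $\GL_a$ acts on functions on $\Mat_{a,b}$ through that of $\GL_b$. The Capelli element $C$ of $\GL_b$ acts as $\sum_I\det(x_I)\det(\partial_I)$, summed over the maximal minors, and its Harish-Chandra image is a product of shifted coordinates. So $C\phi$ vanishes on the matrices of rank less than $b$. Replace $\Phi_1\otimes\phi$ by $D\Phi_1\otimes C\phi$, with $D$ as in Proposition \ref{unfold}. This multiplies the period by a scalar that is nonzero for general parameters.

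Take the central exponent of $\Sigma_2$ large. The period is now absolutely convergent, and it equals the $Y_1$-period of $E_1\otimes\vartheta$, where
$$\vartheta(h)=\int_{[\GL_b]}E_2(g)\sum_{\operatorname{rk}x=b}(C\phi)(h^{-1}xg)\,|\det h|^{-b/2}|\det g|^{a/2}\,dg .$$
Next take the central exponent of $E_1$ large. By Proposition \ref{unfold} the period is $Z(E_1\otimes\vartheta,D\Phi_1)$. We can now remove $C$ and $D$, at the cost of the same scalar.

If $a=b$, then $\vartheta$ is the image of $E_2$ under a Godement--Jacquet integral \cite{GJ}. Outside $S$ this acts by $L^S(\frac12,\Sigma_2)$. With \eqref{RS} we obtain $L^S(1,\Pi_1^\vee\times\Pi_2)L^S(\frac12,\Pi_2)$.

If $a=b+1$, then $\vartheta$ is an Eisenstein series induced from $\Sigma_2\boxtimes1$, whose section is a Godement--Jacquet integral. Outside $S$ the section is $L^S(1,\Sigma_2)$ times the spherical one. Its Jacquet integral contributes $L^S(1,\Sigma_2)^{-1}$. So \eqref{RS} gives
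$$L^S(\tfrac12,\Pi_1^\vee\times(\Sigma_2\boxplus1))=L^S(1,\Pi_1^\vee\times\Pi_2)\,L^S(\tfrac12,\Pi_1^\vee).$$

In all cases the period and the $L$-functions are meromorphic, so the identity continues $Z_S$ meromorphically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
If $W(P;Q)$ is empty, the period is zero by Theorem \ref{descent}. Otherwise $M$ is a product of general linear groups, so $\pi$ is generic. Let $\lambda$ be general and $w\in W(P;Q)$. The local induced representations at $S$ are irreducible. So there is a unique vector $W_{w,S}$, in the representation induced from the Whittaker model on $L$, whose Jacquet integral is $W_{E,S}$.

By the functional equation, $E$ is also the Eisenstein series of $M(w,\lambda)\varphi$. The unramified Jacquet integral from $Q$ to $G$ is $L(1,w\pi_\lambda,\check{\mathfrak u})^{-1}$ \cite{Sh}. So the Whittaker coefficient of $E_w$ along $N\cap L$ is $L^S(1,w\pi_\lambda,\check{\mathfrak u})\,W_{w,S}$ times the normalized spherical vector outside $S$. Theorem \ref{descent} and Proposition \ref{Yeuler} now give the formula, with
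\begin{equation}\label{local}
\mathcal C_{w,S}(W_{E,S},\Phi_S)=\int_{K_S}Z_S\big(\delta_Q^{-1/2}W_{w,S}(\,\cdot\,k),\ (\Phi_S)_{\nu_0,k}\big)\,dk .
\end{equation}

The classical local integrals $Z_S$ are not identically zero. Every compactly supported test function on $Y$ has the form $(\Phi_S)_{\nu_0,1}$, since $Y\bN_{\nu_0}$ is locally closed in $X$. Taking $W_{w,S}$ supported near the identity coset shows that \eqref{local} is not identically zero.
\end{proof}

\subsection{Compatibility with the global numerical conjecture}

Assume that $\pi$ has a discrete parameter with values in $\check M$, and let $\phi_\lambda$ be the parameter of $E$. For general $\lambda$, the connected centralizer of $\phi_\lambda$ in $\check G$ is $Z(\check M)^\circ$. The variety $\check G/\check L$ is the conjugacy class of a cocharacter with centralizer $\check L$. A point is fixed by $\phi_\lambda$ exactly when this cocharacter lands in $Z(\check M)^\circ$. So the fixed points are indexed by $W(P;Q)$. This holds in the full generality of Theorem \ref{descent}.

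In rows A--C, the centre of $\check G$ acts on $\check V$ by a character of infinite order, and in rows D and E we have $\check V=0$. So for general $\lambda$, the fixed points on $\check X=\check G\times^{\check L}\check V$ lie on the zero section. At the point indexed by $w$, the tangent space is $\check\fg/\check{\mathfrak l}\oplus\check V$, with the parameter acting through $w\phi_\lambda$. The base directions are evaluated at $1$ and the fibre directions at $\frac12$. Thus Theorem \ref{euler} has the terms predicted by Conjecture \ref{conj}.

\begin{eg}
Theorem \ref{descent} also applies to exceptional groups. Let $G$ be simply connected of type $E_7$, let $\mathsf f$ be of type $D_4$, and take $H=\Sp_6$ and $V=\std$. Then $G_0$ has type $A_5$, and the variety $X_0$ of \S\ref{reduction} is row D up to the centre. So $X$ has maximal rank, and $\mu_0=(1,1,1)$ in $\Sp_6$. Under $G_2\times\Sp_6$ we have $\fg=(14,1)\oplus(1,21)\oplus(7,14)$. Hence $N_Q$ has dimension $6+7\cdot3=27$, and $L$ has type $E_6$. The period is therefore a sum over the $\check M$-fixed points of $\check G/\check L$. It has $56$ terms for the Borel subgroup, and it vanishes unless $M$ is conjugate into $L$.
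\end{eg}

\end{document}
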